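# Deterministic computation of the $\Phi^4_3$ functional integral in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Euclidean $\Phi^4_3$ field theory on the three dimensional torus, we study the cost of computing the renormalized partition function and the Schwinger functions of the continuum limit. We prove that a deterministic algorithm obtains them to accuracy $\varepsilon$ with a number of bit operations polynomial in $1/\varepsilon$. The coupling and the mass are arbitrary and do not affect the degree of this polynomial. They may be complex, provided the coupling has positive real part. The algorithm integrates out one Gaussian coordinate at a time and represents each marginal density by a sparse Taylor polynomial.

## 1 Introduction

The subject of this paper is the numerical evaluation of the formal integral
$$
\int O(\varphi)\exp\Big(-\int_{\mathbb T}\tfrac12|\nabla\varphi|^2+\tfrac12\varphi^2+\lambda\varphi^4+\mu\varphi^2+\text{counterterms}\Big)\,\mathrm d\varphi \tag{1.1}
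$$
over fields on $\mathbb T:=\mathbb R^3/\mathbb Z^3$. We have two tasks in mind.

- **Schwinger functions.** For $\lambda>0$ and $\mu\in\mathbb R$, the normalized weight in (1.1) is the $\Phi^4_3$ measure, a basic example of an interacting quantum field. One wants its moments and its Laplace transform, in particular at strong coupling.
- **Complex parameters.** To locate zeros of the partition function, one has to evaluate (1.1) for non-real $\lambda$, $\mu$ or external field. The weight then oscillates.

Giving a meaning to (1.1) is a classical achievement of constructive field theory [13, 11, 8], for which there are also recent approaches [2, 14]. These constructions remove an ultraviolet cutoff, but they do not bound the work needed to evaluate the limit. The obvious methods do not give a good bound. The perturbation series diverges [10]. Tensor product quadrature has a cost exponential in the number of retained modes. The limit measure is moreover singular with respect to the Gaussian free field [3], so there is no limiting density to approximate.

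For real parameters one may turn to Markov chain Monte Carlo. The strongest mixing result we know of is due to Bauerschmidt and Dagallier [7], who prove a log-Sobolev inequality uniformly in the lattice spacing, at every coupling in finite volume. Their proof uses correlation inequalities, and the resulting methods are randomized.

Deterministic algorithms for partition functions usually rest on zero-free regions [4, 17], on cluster expansions [15] or on decay of correlations. For continuous variables they have been developed in [12, 5], under smallness conditions on the interactions of each variable. Discretizations of (1.1) fall outside these regimes, since their correlation length in lattice units tends to infinity.

This leaves the question of whether (1.1) can be computed deterministically in time polynomial in the inverse accuracy. To our knowledge it has been open for every $\lambda\ne0$, and for non-real $\lambda$ we do not know of a randomized polynomial algorithm either. We answer it affirmatively for all $\lambda$ with $\operatorname{Re}\lambda>0$.

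We expand the field in independent Gaussian coordinates, split their range into boxes, and integrate on each box from the finest coordinate to the coarsest. After an explicit factor is divided out, the marginal densities turn out to be holomorphic on polydiscs whose radii grow with the frequency, with bounds independent of the cutoff. They can therefore be stored as sparse polynomials.

Several ingredients have precedents. Sparse Taylor approximation on growing polydiscs is due to Cohen, DeVore and Schwab [9]. Zech and Marzouk [18] showed that such holomorphy passes to successive marginal and conditional densities, with constants independent of the dimension. Both works assume an absolutely summable expansion of the field, which fails here. The use of third order perturbation theory as an approximate effective potential, and the distinction between small and large fields, go back to [13, 8]. Discrete phase cell coordinates appear in [6], and weighted $\ell^1$ norms of Taylor coefficients in [1]. As in [2], we control large fields by a Cameron–Martin norm together with the $L^4$ norm.

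### 1.1 Contributions and outline

Sec. 2 defines the model and states the main result, Thm. 2.2. In Sec. 3 we introduce the coordinates and the perturbative potentials. The central estimate is Prop. 4.2 in Sec. 4. It shows that integrating out one coordinate is a linear operator on an algebra of power series, and that the product of all operator norms is bounded independently of the cutoff. In Sec. 5 we deduce the algebraic rate of convergence in the cutoff that the algorithm requires. Sec. 6 describes the sparse truncation and the algorithm. The proofs are collected in the appendices. They use only textbook facts, and no result from constructive field theory.

## 2 Main result

Fix a smooth function $\vartheta:[0,\infty)\to[0,\pi/2]$ with $\vartheta=0$ on $[0,\frac12]$ and $\vartheta=\pi/2$ on $[1,\infty)$. We require that it can be evaluated to accuracy $\delta$ in time polynomial in $1/\delta$, which holds for the usual constructions from $e^{-1/t}$. Set $\chi(\xi):=\cos\vartheta(|\xi|)$, and let $S_j$ be the Fourier multiplier on $\mathbb T$ with symbol $\chi(2^{-j}k)$, $k\in\mathbb Z^3$. We write $\langle f,h\rangle:=\int_{\mathbb T}fh$ and $\|\cdot\|_s$ for the norm of $L^s(\mathbb T)$. For $x\in\mathbb T$, $|x|$ is the distance to $0$.

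Let $\varphi$ be the centered Gaussian field with covariance $(1-\Delta)^{-1}$. For $J\in\mathbb N$, the field $\varphi_J:=S_J\varphi$ has covariance $C_J(x-x')$, where
$$
C_J(x):=\sum_{k\in\mathbb Z^3}\frac{\chi(2^{-J}k)^2}{1+4\pi^2|k|^2}e^{2\pi ik\cdot x}.
$$
Define the Hermite polynomials by $e^{tu-ct^2/2}=\sum_m H_m(u;c)t^m/m!$. The interaction, with the usual counterterms, is $V_J:=V^{(1)}_J+V_J^{(2)}$, where
$$
V_J^{(1)}(f):=\lambda\int_{\mathbb T}H_4(f;C_J(0)),\qquad V_J^{(2)}(f):=(\mu+48\lambda^2s_J)\int_{\mathbb T}H_2(f;C_J(0)),\qquad s_J:=\int_{\mathbb T}C_J^3 .
$$
The divergent part of the vacuum energy is
$$
\Omega_J:=-12\lambda^2\int_{\mathbb T} C_J^4+288\lambda^3\iint C_J(x)^2C_J(x')^2C_J(x-x')^2\,\mathrm dx\,\mathrm dx'.
$$
The cutoff version of (1.1) is then
$$
Z_J(O):=\mathbb E\big[O(\varphi_J)\exp(\Omega_J-V_J(\varphi_J))\big].
$$

**Assumption 2.1.** The following hold:

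(a) $\lambda,\mu\in\mathbb C$ and $\operatorname{Re}\lambda>0$;

(b) $O(f)=e^{\langle h_0,f\rangle}\prod_{l=1}^q\langle h_l,f\rangle$ with $q\ge0$ and complex trigonometric polynomials $h_0,\dots,h_q$;

(c) $\lambda$, $\mu$ and the Fourier coefficients of the $h_l$ have rational real and imaginary parts.

Condition (c) is used only to count bit operations.

**Theorem 2.2.** *There exists $p<\infty$ with the following property. Let $\lambda,\mu,O$ satisfy Assumption 2.1. Then $Z(O):=\lim_{J\to\infty}Z_J(O)$ exists. Moreover, there are a constant $C$ and a deterministic algorithm which, given $\varepsilon\in(0,\frac12)$, returns a number $\tilde Z$ with*
$$
|Z(O)-\tilde Z|\le\varepsilon
$$
*after at most $C\varepsilon^{-p}$ bit operations. If $\lambda>0$ and $\mu\in\mathbb R$, then $Z(1)>0$ and the same statement holds for $Z(O)/Z(1)$.*

**Example 2.3** (Schwinger functions). Let $\lambda>0$ and $\mu\in\mathbb R$. The $\Phi^4_3$ measure is the weak limit of the probability measures with density proportional to $e^{-V_J(S_J\varphi)}$ with respect to the law of $\varphi$. On real fields, $|O|^2$ is again of the form (b), so Thm. 2.2 provides uniform integrability. Hence $Z(O)/Z(1)$ is the expectation of $O$ under the $\Phi^4_3$ measure. The choice $h_0=0$ gives all Schwinger functions in momentum space. The choice $q=0$ gives the Laplace and Fourier transforms.

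**Remark 2.4.** The exponent $p$ is independent of $\lambda$, $\mu$ and $O$, while $C$ depends on them. Our proof gives very large values for both. The theorem determines the complexity class of the problem, and we do not claim that the algorithm is practical.

Throughout, Assumption 2.1 is in force. Constants $C$, and those hidden in $\lesssim$, depend only on $\lambda,\mu,O$ and $\vartheta$.

## 3 Phase cell coordinates and effective potentials

Let $\sigma(\xi):=\chi(\xi)\sin\vartheta(2|\xi|)$. Set $\sigma_0:=\chi$ and $\sigma_j:=\sigma(2^{-j}\,\cdot)$ for $j\ge1$. For a *level* $j\ge0$, with $K=2^j$, and for each of the $8K^3$ points $z\in(2K)^{-1}\mathbb Z^3/\mathbb Z^3$, define the real function
$$
\psi_{j,z}(x):=(2K)^{-3/2}\sum_{k\in\mathbb Z^3}\frac{\sigma_j(k)}{(1+4\pi^2|k|^2)^{1/2}}e^{2\pi ik\cdot(x-z)}.
$$
Its spectrum lies in $\{|k|<K\}$, and also in $\{|k|>K/4\}$ if $j\ge1$. We enumerate these functions as $\psi_1,\psi_2,\dots$ by increasing level. Let $j(i)$ be the level of $\psi_i$, and let $K_i:=2^{j(i)}$. The number of functions of level at most $j$ is denoted by $M_j\le10\cdot8^j$. We put $M_{-1}:=0$ and $j(0):=-1$.

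**Lemma 3.1.** *Let $g_1,g_2,\dots$ be independent standard Gaussian variables.*

*(i) The field $\varphi_J$ has the law of $\sum_{i\le M_J}g_i\psi_i$.*

*(ii) For $m\in\{0,1\}$ and $K=2^j$ we have $|\nabla^m\psi_{j,z}(x)|\lesssim K^{1/2+m}(1+K|x-z|)^{-20}$. In particular,*
$$
\sum_z|\psi_{j,z}(x)|\lesssim K^{1/2},\qquad\|\psi_{j,z}\|_1\lesssim K^{-5/2},\qquad\Big\|\sum_zb_z\psi_{j,z}\Big\|_2\lesssim K^{-1}\Big(\sum_zb_z^2\Big)^{1/2}. \tag{3.1}
$$

Fix $J$ and write $M:=M_J$. For $0\le n\le M$ and a trigonometric polynomial $f$, let $X_k:=V_J^{(k)}(f+\sum_{n<i\le M}g_i\psi_i)$ for $k=1,2$. With $\kappa$ denoting joint cumulants, define
$$
P_n^{(1)}(f):=\mathbb EX_1,\qquad P_n^{(2)}(f):=\mathbb EX_2-\tfrac12\kappa(X_1,X_1),\qquad P_n^{(3)}(f):=\tfrac16\kappa(X_1,X_1,X_1)-\kappa(X_1,X_2).
$$
Equivalently, as formal power series in $t$,
$$
\mathbb E\exp(-tX_1-t^2X_2)=\exp\Big(-\sum_{k=1}^3t^kP_n^{(k)}(f)\Big)\mod t^4. \tag{3.2}
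$$
At the two ends of the range of $n$, Wick's theorem gives
$$
P_M^{(1)}=V_J^{(1)},\quad P_M^{(2)}=V_J^{(2)},\quad P_M^{(3)}=0,\qquad P_0^{(1)}(f)=\lambda\int f^4,\quad P_0^{(2)}(0)+P_0^{(3)}(0)=\Omega_J. \tag{3.3}
$$

The functionals $P_n^{(k)}$ are polynomial in $f$. They therefore make sense when $f$ takes values in a commutative unital Banach algebra $\mathcal A$. The next lemma contains all the renormalization that we need.

**Lemma 3.2.** *Let $0\le j\le J$, $K=2^j$, $M_{j-1}\le n\le M_j$ and $A\ge1$. Let $f,f':\mathbb T\to\mathcal A$ have spectrum in $\{|k|\le K\}$ and satisfy $\|f\|_\infty,\|f'\|_\infty\le A\sqrt K$.*

*(i) For $k=1,2,3$,*
$$
\|P_n^{(k)}(f)-P_n^{(k)}(f')\|\lesssim(1+j)A^7K^{5/2-k}\|f-f'\|_1 .
$$

*(ii) Let $\hat P_n^{(k)}$ be defined with the cutoff $J+1$. Then $\hat P_n^{(k)}-P_n^{(k)}$ satisfies the same bound with an additional factor $\omega_j:=2^{-(J-j)/5}$.*

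Next we pass to bounded variables. Let
$$
\eta:=\tfrac1{200},\qquad\tau_i:=\lceil K_i^\eta\rceil,\qquad\mathcal B_J:=\prod_{i\le M}2\tau_i\mathbb Z .
$$
We write $g_i=b_i+y_i$ with $b\in\mathcal B_J$ and $y_i\in[-\tau_i,\tau_i)$. Let $\pi_J(b)$ be the probability of the box with center $b$. Given $b$, the $y_i$ are independent, and we denote their laws by $\gamma_i$. The *background field* and the *energy* of the box are
$$
B:=\sum_ib_i\psi_i,\qquad\mathcal E(b):=1+|b|^2+\|B\|_4^4,
$$
where $|b|$ is the Euclidean norm.

**Lemma 3.3.** *We have $\pi_J(b)\le e^{-|b|^2/8}$ and $\inf_J\pi_J(0)>0$. For each $s>0$, the sum $\sum_{b\in\mathcal B_J}e^{-s|b|^2}$ is bounded independently of $J$.*

## 4 Analyticity of the marginal densities

Let $r_i:=2\tau_i$, and let $\rho$ be either of the sequences $r=(r_i)$ and $r^2=(r_i^2)$. We denote by $\mathcal A_n^\rho$ the Banach algebra of power series $Q=\sum_\nu Q_\nu y^\nu$ in $y_1,\dots,y_n$ with
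$$
\|Q\|_\rho:=\sum_{\nu\in\mathbb N_0^n}|Q_\nu|\rho^\nu<\infty .
$$
In particular $\mathcal A_0^\rho=\mathbb C$. We regard $Y_n:=\sum_{i\le n}y_i\psi_i$ as a function from $\mathbb T$ to $\mathcal A_n^\rho$.

Fix $b\in\mathcal B_J$. Perturbation theory at level $j$ is accurate only where the background is not too large. We therefore clip the background at height $\beta_j:=2^{j(1/2+3\eta)}$ and set
$$
B^{(j)}:=S_j\big(\max\{-\beta_j,\min\{B,\beta_j\}\}\big),\qquad B^{(-1)}:=0 .
$$
The clipped field is used only in the terms of second and third order:
$$
W_n:=P_n^{(1)}(B+Y_n)+(P_n^{(2)}+P_n^{(3)})(B^{(j(n))}+Y_n),\qquad D_n:=W_n-W_{n-1}.
$$
These are polynomials of degree at most $8$ in $y_1,\dots,y_n$. Define linear operators $T_n:\mathcal A_n^\rho\to\mathcal A_{n-1}^\rho$ and series $Q_M,\dots,Q_0$ by
$$
T_nQ:=\int e^{-D_n}Q\,\mathrm d\gamma_n(y_n),\qquad Q_M:=O(B+Y_M)e^{W_M-V_J(B+Y_M)},\qquad Q_{n-1}:=T_nQ_n. \tag{4.1}
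$$
By induction, $e^{-W_n}Q_n$ is the integral of $(Oe^{-V_J})(B+Y_M)$ over $y_{n+1},\dots,y_M$. It is thus the unnormalized marginal density of the first $n$ coordinates on the box. Since $W_0=\lambda\|B\|_4^4+\Omega_J$ by (3.3), we obtain the exact formula
$$
Z_J(O)=\sum_{b\in\mathcal B_J}w_J(b)\,Q_0(b),\qquad w_J(b):=\pi_J(b)e^{-\lambda\|B\|_4^4}. \tag{4.2}
$$

We first look at the increment in which the clipped field is used everywhere. With $j=j(n)$, let
$$
d_n^{(k)}:=P_n^{(k)}(B^{(j)}+Y_n)-P_{n-1}^{(k)}(B^{(j)}+Y_{n-1}),\qquad D_n^0:=\sum_{k=1}^3d_n^{(k)},\qquad a_n:=K_n^{-7/8}.
$$

**Lemma 4.1.** *We have $\|D_n^0\|_\rho\lesssim a_n$. If $b_n=0$, then $\|\int e^{-D_n^0}\,\mathrm d\gamma_n-1\|_\rho\lesssim a_n^4$.*

The numbers $a_n$ are not summable, but their fourth powers are:
$$
\sum_{n>M_j}a_n^4\lesssim2^{-j/2}. \tag{4.3}
$$
Only the fourth powers matter, for the following reason. On a monomial that does not contain $y_n$, the operator $T_n$ acts as multiplication by $T_n1$, which Lemma 4.1 controls. On a monomial that contains $y_n$ there is no such cancellation. However, the integration then gains a factor $\tau_n/\rho_n\le\frac12$, which absorbs the error $a_n$. The errors caused by clipping turn out to be sublinear in the energy.

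**Proposition 4.2.** *There exist $\theta\in(0,1)$ and $C$ such that, with $\Xi(b):=\exp(C\mathcal E(b)^{1-\theta})$,*
$$
\prod_{n=1}^M\max\{1,\|T_n\|_{\mathcal A_n^\rho\to\mathcal A_{n-1}^\rho}\}\le\Xi(b),\qquad\|Q_M\|_\rho\le\Xi(b),\qquad\max_ne^{\|D_n\|_\rho}\le\Xi(b)
$$
*for all $J$, all $b\in\mathcal B_J$ and $\rho\in\{r,r^2\}$.*

In particular $\|Q_n\|_\rho\le\Xi(b)^2$ for all $n$. Let $c_0:=\frac14\min\{\frac18,\operatorname{Re}\lambda\}$. By Lemma 3.3 we have $|w_J(b)|\lesssim e^{-4c_0\mathcal E(b)}$, while $\Xi(b)^4\lesssim e^{2c_0\mathcal E(b)}$. Applying Lemma 3.3 with $s=c_0$ gives
$$
\sum_{b\in\mathcal B_J:\ \mathcal E(b)>R}|w_J(b)|\,\Xi(b)^4\lesssim e^{-c_0R}\qquad\text{for all }R\ge0. \tag{4.4}
$$
For $R=0$, this shows that $Z_J(O)$ is bounded uniformly in $J$.

## 5 Convergence of the cutoff integrals

For real parameters, the existence of the ultraviolet limit is classical [11, 2]. The algorithm needs a rate, and needs it for complex parameters as well. It follows by comparing the recursions (4.1) for two consecutive cutoffs.

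**Theorem 5.1.** *The limit $Z(O)=\lim_JZ_J(O)$ exists, and*
$$
|Z(O)-Z_J(O)|\lesssim2^{-J/40}.
$$
*If $\lambda>0$ and $\mu\in\mathbb R$, then $Z(1)>0$.*

We have not optimized the exponent. Any algebraic rate implies that polynomially many coordinates suffice.

## 6 Convergence of the sparse approximation

For $L\ge1$ define the downward closed index set
$$
\Lambda_L:=\{\nu\in\mathbb N_0^M:\ r^\nu\le L\}.
$$
Let $\Pi_L$ delete all monomials whose exponent is not in $\Lambda_L$. The sparse version of (4.1) is
$$
\tilde Q_M:=\Pi_LQ_M,\qquad\tilde Q_{n-1}:=\Pi_LT_n\tilde Q_n. \tag{6.1}
$$
Here both choices of radii in Prop. 4.2 come into play. The larger one makes each truncation error small, and the smaller one keeps these errors from growing.

**Theorem 6.1.** *For all $J$, $b\in\mathcal B_J$, $L\ge1$ and $0\le n\le M$,*
$$
|\Lambda_L|\lesssim L^{800},\qquad\|Q_n-\tilde Q_n\|_r\le\frac{(M+1)\,\Xi(b)^3}{L}.
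$$

Given $\varepsilon$, the algorithm proceeds as follows.

1. Set $J:=\lceil40\log_2(1/\varepsilon)\rceil$, $R:=\lceil c_0^{-1}\log(1/\varepsilon)\rceil$ and $L:=\lceil(M_J+1)/\varepsilon\rceil$.
2. List a set $\mathcal S\subseteq\mathcal B_J$ with $\{\mathcal E\le R\}\subseteq\mathcal S\subseteq\{\mathcal E\le R+1\}$.
3. For each $b\in\mathcal S$, run the recursion (6.1).
4. Return $\sum_{b\in\mathcal S}w_J(b)\tilde Q_0(b)$.

By Thm. 5.1, (4.2), (4.4) and Thm. 6.1,
$$
\Big|Z(O)-\sum_{b\in\mathcal S}w_J(b)\tilde Q_0(b)\Big|\lesssim2^{-J/40}+e^{-c_0R}+\frac{M+1}L\lesssim\varepsilon. \tag{6.2}
$$
In Appendix D.2 we check that the four steps can be carried out to sufficient precision in polynomial time. This proves Thm. 2.2.

## 7 Conclusions

On a fixed torus, the continuum $\Phi^4_3$ integral can be computed deterministically in time polynomial in $1/\varepsilon$, at any coupling with positive real part. Neither strong coupling nor an oscillating weight changes the exponent. The argument needs no correlation inequality and no zero-free region, because the recursion (4.1) is linear and never takes a logarithm.

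We have not studied the dependence of the cost on the volume, and the optimal exponent remains open. In particular, we do not know whether a deterministic method can improve on the Monte Carlo cost $\varepsilon^{-2}$.

## A Proofs of Sec. 3

By Poisson summation, the kernel of $S_j$ has $L^1$ norm $\lesssim1$, and its gradient has $L^1$ norm $\lesssim2^j$. Hence the $S_j$ are uniformly bounded on every $L^s$. If $f$ has spectrum in $\{|k|\le K\}$ with $K=2^j$, then $f=S_{j+1}f$. This gives Bernstein's inequality, also for Banach space valued $f$:
$$
\|f(\cdot+u)-f\|_s\lesssim K|u|\,\|f\|_s. \tag{A.1}
$$

### A.1 Lemma 3.1

Since $\chi=1$ on the support of $\chi(2\,\cdot)$, we have $\sigma^2=\chi^2-\chi(2\,\cdot)^2$. Thus $\sum_{j\le J}\sigma_j^2=\chi(2^{-J}\cdot)^2$. For $|k|,|k'|<K$, the sum of $e^{2\pi i(k-k')\cdot z}$ over the grid equals $(2K)^3\delta_{kk'}$. It follows that $\sum_{i\le M_J}\psi_i(x)\psi_i(x')=C_J(x-x')$, which is (i).

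For $j=0$ the functions are constant. For $j\ge1$ the symbol of $\psi_{j,z}$ is $(2K)^{-3/2}K^{-1}F_K(k/K)$, where $F_K(\xi):=\sigma(\xi)(K^{-2}+4\pi^2|\xi|^2)^{-1/2}$. The $F_K$ are supported in $\{\frac14\le|\xi|\le1\}$, and each of their derivatives is bounded uniformly in $K$. Poisson summation gives the pointwise bound in (ii). The first two bounds in (3.1) follow by summation and integration. The third follows from them by the Schur test. ∎

### A.2 Lemma 3.2

**Step 1.** We bound the covariances. Put
$$
\Gamma(x,x'):=\sum_{n<i\le M}\psi_i(x)\psi_i(x'),\qquad\Gamma^-(x,x'):=\sum_{i\le n}\psi_i(x)\psi_i(x'),\qquad c_n(x):=\Gamma^-(x,x).
$$
By Lemma 3.1 (ii), for every level $j'$, with $K'=2^{j'}$, and for $m\in\{0,1\}$,
$$
\sum_{j(i)=j'}|\nabla^m\psi_i(x)||\psi_i(x')|\lesssim K'^{1+m}(1+K'|x-x'|)^{-10}. \tag{A.2}
$$
The kernel $\Gamma$ involves only levels $j'\ge j$, and $\Gamma^-$ only levels $j'\le j$. With $G(u):=|u|^{-1}(1+K|u|)^{-4}$, summation over the levels gives
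$$
|\Gamma(x,x')|\lesssim G(x-x'),\qquad|\Gamma^-(x,x')|\lesssim\min\{K,|x-x'|^{-1}\}.
$$
Likewise $|C_J(u)|\lesssim\min\{2^J,|u|^{-1}\}$, so that $|s_J|\lesssim1+J$. By scaling,
$$
\|G\|_s\lesssim K^{1-3/s}\quad(1\le s\le\tfrac52),\qquad\int G(u)^3|u|^\alpha\,\mathrm du\lesssim K^{-\alpha}\quad(\alpha=\tfrac12,1). \tag{A.3}
$$
Let $\Gamma_z:=\Gamma(\cdot,z)$. By (A.2), its part of level $j'$ has $L^2$ norm $\lesssim K'^{-1/2}$, and the gradient of that part has $L^2$ norm $\lesssim K'^{1/2}$. Therefore
$$
\|\Gamma_z\|_2\lesssim K^{-1/2},\qquad\|\Gamma_z(\cdot+u)-\Gamma_z\|_2\lesssim\sum_{j'}K'^{-1/2}\min\{1,K'|u|\}\lesssim|u|^{1/2}. \tag{A.4}
$$

**Step 2.** We compute the potentials. Let $f_m(x):=H_m(f(x);c_n(x))$ and $\zeta:=\sum_{n<i\le M}g_i\psi_i$. The addition formula for Hermite polynomials reads
$$
H_m(f(x)+\zeta(x);C_J(0))=\sum_{k=0}^m\binom mkf_{m-k}(x)H_k(\zeta(x);\Gamma(x,x)).
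$$
We write $\Gamma^k$ for pointwise powers. Wick's theorem [16] gives $P_n^{(1)}(f)=\lambda\int f_4$, $\mathbb EX_2=(\mu+48\lambda^2s_J)\int f_2$, and
$$
\kappa(X_1,X_1)=\lambda^2\sum_{k=1}^4k!\binom4k^2\iint\Gamma^kf_{4-k}(x)f_{4-k}(x'),
$$
$$
\kappa(X_1,X_2)=\lambda(\mu+48\lambda^2s_J)\iint\big(8\Gamma f_3(x)f(x')+12\Gamma^2f_2(x)\big).
$$
Moreover $\kappa(X_1,X_1,X_1)=\lambda^3\sum_\alpha I_\alpha$, where
$$
I_\alpha:=\prod_{i=1}^3\frac{4!}{e_i!\,\alpha_i!}\iiint\Gamma(x_2,x_3)^{\alpha_1}\Gamma(x_1,x_3)^{\alpha_2}\Gamma(x_1,x_2)^{\alpha_3}f_{e_1}(x_1)f_{e_2}(x_2)f_{e_3}(x_3)
$$
and $e_i:=4-\sum_{i'\ne i}\alpha_{i'}$. The sum runs over all $\alpha\in\mathbb N_0^3$ with at most one zero entry and with all $e_i\ge0$.

The indices with an entry larger than $2$ are the six permutations of $(3,1,0)$, with coefficient $384$, and the three permutations of $(3,1,1)$, with coefficient $1152$. Introduce the symmetric operator
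$$
(\mathcal Kf)(x):=\int\Gamma(x,x')^3f(x')\,\mathrm dx'-s_Jf(x),
$$
and write $(\Gamma f_3)(x):=\int\Gamma(x,x')f_3(x')\,\mathrm dx'$. Since $48\cdot8=384$ and $48\cdot12=1152/2$, all terms containing $s_J$ combine with triple lines. Up to terms independent of $f$,
$$
P_n^{(2)}(f)=\mu\int f^2-48\lambda^2\langle f,\mathcal Kf\rangle-8\lambda^2\langle\Gamma f_3,f_3\rangle-36\lambda^2\iint\Gamma^2f_2(x)f_2(x'),
$$
$$
\begin{aligned}
P_n^{(3)}(f)={}&384\lambda^3\langle\Gamma f_3,\mathcal Kf\rangle+576\lambda^3\int f_2(z)\langle\Gamma_z,\mathcal K\Gamma_z\rangle\,\mathrm dz\\
&-8\lambda\mu\langle\Gamma f_3,f\rangle-12\lambda\mu\iint\Gamma^2f_2(x)+\frac{\lambda^3}6\sum_{\max_i\alpha_i\le2}I_\alpha .
\end{aligned}
$$

**Step 3.** We estimate the terms without $\mathcal K$. Since $c_n\lesssim K$,
$$
\|f_m(x)\|\lesssim(A\sqrt K)^m,\qquad\|f_m(x)-f_m'(x)\|\lesssim(A\sqrt K)^{m-1}\|f(x)-f'(x)\|.
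$$
Consider a term without $\mu$ that has $k$ vertices and $l$ lines and depends on $f$. Its degree in $f$ is $4k-2l\le8$. If one vertex is held fixed, the integral of the absolute value of its kernel over the other vertices is $\lesssim K^{l-3(k-1)}$.

Indeed, for two vertices, and for three vertices forming a path, this follows from (A.3) with $s\in\{1,2\}$. For a triangle we have $l\in\{3,4,5\}$, because $I_{(2,2,2)}$ is independent of $f$. The exponents $l/(2\alpha_i)$ are at least $1$, and their reciprocals sum to $2$. Young's convolution inequality then gives the bound $\|G\|_{l/2}^l\lesssim K^{l-6}$.

Replacing $f$ by $f'$ at one vertex after another therefore changes the term by at most a constant times
$$
K^{l-3(k-1)}(A\sqrt K)^{4k-2l-1}\|f-f'\|_1\le A^7K^{5/2-k}\|f-f'\|_1 .
$$
For the three terms containing $\mu$, the same argument gives the factors $AK^{1/2}$, $A^3K^{-1/2}$ and $AK^{-1/2}$, as required.

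**Step 4.** We estimate the terms with $\mathcal K$. The function
$$
\varsigma(x):=\int\Gamma(x,x')^3\,\mathrm dx'-s_J=-\int\Gamma^-\,(C_J^2+C_J\Gamma+\Gamma^2)\,\mathrm dx' \tag{A.5}
$$
satisfies $|\varsigma|\lesssim\int\min\{K,|u|^{-1}\}|u|^{-2}\,\mathrm du\lesssim1+j$. We have
$$
(\mathcal Kf)(x)=\int\Gamma(x,x')^3(f(x')-f(x))\,\mathrm dx'+\varsigma(x)f(x).
$$
By (A.1) and (A.3), the operator $\mathcal K$ has norm $\lesssim1+j$ in $L^1$ and in $L^\infty$ on functions with spectrum in $\{|k|\le K\}$. By symmetrization, (A.3) and (A.4),
$$
|\langle\Gamma_z,\mathcal K\Gamma_z\rangle|=\Big|\int\varsigma\,\Gamma_z^2-\frac12\iint\Gamma(x,x')^3(\Gamma_z(x)-\Gamma_z(x'))^2\Big|\lesssim\frac{1+j}K. \tag{A.6}
$$
The integral operator $\Gamma$ has norm $\lesssim K^{-2}$ in $L^1$ and in $L^\infty$. Hence the three terms with $\mathcal K$ change by at most $C(1+j)\|f-f'\|_1$ times $AK^{1/2}$, $A^3K^{-1/2}$ and $AK^{-1/2}$, respectively. This proves (i).

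**Step 5.** We prove (ii). Passing to the cutoff $J+1$ leaves $\Gamma^-$ and the $f_m$ unchanged, and it adds $\Theta:=C_{J+1}-C_J$ to $\Gamma$ and to $C_J$. With $N:=2^J$ we have $|\Theta(u)|\lesssim N(1+N|u|)^{-10}$. Consequently
$$
\|\Theta\|_s\lesssim N^{1-3/s}\le\omega_jK^{1-3/s}\quad(1\le s\le\tfrac52),\qquad\int|\Theta(u)||u|^{-1}\,\mathrm du\lesssim N^{-1}\le\omega_jK^{-1}.
$$
A power $\Gamma^m$ changes by at most $C|\Theta|G^{m-1}$. By Hölder's inequality, the change in each term of Step 3 obeys the bound given there, with one factor $\|G\|_s$ replaced by $\|\Theta\|_s$. This gains $\omega_j$.

In Step 4, the change of $\Gamma^3$ contributes $\int|\Theta|G^2|u|\lesssim\omega_jK^{-1}$ in place of $\int G^3|u|$. By (A.5), the change of $\varsigma$ is $\lesssim K\int|\Theta||u|^{-1}\lesssim\omega_j$. The change of the operator $\Gamma$ has norm $\lesssim\omega_jK^{-2}$. Finally, if one factor $\Gamma_z$ in (A.6) is replaced by $\Theta(\cdot-z)$, the Cauchy–Schwarz inequality bounds the result by
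$$
C\|\Theta\|_2\Big((1+j)K^{-1/2}+\int G^3|u|^{1/2}\Big)\lesssim\omega_j\frac{1+j}K.
$$
Thus every term gains the factor $\omega_j$. ∎

### A.3 Lemma 3.3

If $b_i\ne0$, then $g_i$ has the sign of $b_i$ on the box and $|g_i|\ge|b_i|/2$. This event has probability at most $e^{-b_i^2/8}$. For every $s>0$,
$$
\sum_ie^{-s\tau_i^2}\le\sum_j8^{j+1}\exp(-s2^{2\eta j})<\infty .
$$
Hence $\prod_i\mathbb P(|g_i|<\tau_i)>0$. Since $\sum_{m\in\mathbb Z}e^{-4s\tau_i^2m^2}\le1+C_se^{-4s\tau_i^2}$, the product of these sums over all $i$ is finite. ∎

## B Proofs of Sec. 4

We omit the subscript $\rho$. Let $n\le M_j$ and $K=2^j$. By (3.1), and since $\rho_i\lesssim K_i^{2\eta}$,
$$
\|Y_n(x)\|=\sum_{i\le n}\rho_i|\psi_i(x)|\lesssim K^{-\eta}\beta_j,\qquad|B^{(j)}(x)|\lesssim\beta_j. \tag{B.1}
$$
Because $\gamma_n$ is supported in $[-\tau_n,\tau_n]$ and $\tau_n\le\rho_n$,
$$
\Big\|\int y_n^mQ\,\mathrm d\gamma_n\Big\|\le\tau_n^m\|Q\|\qquad\text{for all }m\ge0,\ Q\in\mathcal A_n^\rho. \tag{B.2}
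$$

### B.1 Lemma 4.1

Let $j=j(n)$, $K=2^j$ and $f:=B^{(j)}+Y_{n-1}$. Write $d_k:=d_n^{(k)}=u_k+v_k$ with
$$
u_k:=P_n^{(k)}(f+y_n\psi_n)-P_n^{(k)}(f),\qquad v_k:=P_n^{(k)}(f)-P_{n-1}^{(k)}(f).
$$
By (B.1), Lemma 3.2 applies with $A\lesssim K^{3\eta}$. Since $\|y_n\psi_n\|_1\lesssim K^{2\eta-5/2}$ and $24\eta\le\frac18$,
$$
\|u_k\|\lesssim(1+j)K^{23\eta-k}\lesssim a_n^k. \tag{B.3}
$$

Let $\mathbb E_n$ denote integration of $y_n$ against the standard Gaussian law. By (3.2) and Fubini's theorem,
$$
\mathbb E_n\exp(-td_1-t^2d_2-t^3d_3)=1\mod t^4. \tag{B.4}
$$
The $v_k$ do not depend on $y_n$. Comparing coefficients therefore yields
$$
v_1=-\mathbb E_nu_1,\qquad v_2=-\mathbb E_n\big(u_2-\tfrac12d_1^2\big),\qquad v_3=-\mathbb E_n\big(u_3-d_1d_2+\tfrac16d_1^3\big). \tag{B.5}
$$
All polynomials here have degree at most $12$ in $y_n$. On such polynomials $\mathbb E_n$ has norm $\lesssim1$, because $\rho_n\ge1$. From (B.3) and (B.5) we obtain successively $\|d_k\|\lesssim a_n^k$ for $k=1,2,3$. This gives the first claim.

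Let $\Psi$ be the Taylor polynomial of order three in $t$ of the exponential in (B.4), evaluated at $t=1$. Then $\mathbb E_n\Psi=1$ and $\|\Psi\|\lesssim1$. Comparison with the power series of $\exp(C(a+a^2+a^3))$ at $a=a_n\le1$ shows that $\|e^{-D_n^0}-\Psi\|\lesssim a_n^4$.

If $b_n=0$, the moments of $\gamma_n$ up to order $12$ differ from the Gaussian moments by at most $Ce^{-\tau_n^2/4}\lesssim a_n^4$. Hence $\|\int\Psi\,\mathrm d\gamma_n-1\|\lesssim a_n^4$, and the second claim follows. ∎

### B.2 Prop. 4.2

Write $\mathcal E=\mathcal E(b)$ and $E_n:=D_n-D_n^0$.

**Step 1.** We show that
$$
\|T_n\|\le\exp\big(C(a_n^4+a_n\mathbf 1_{b_n\ne0}+\|E_n\|)\big). \tag{B.6}
$$
Expand $Q=\sum_mQ^{[m]}y_n^m$ with $Q^{[m]}\in\mathcal A_{n-1}^\rho$. Then $\|Q\|=\sum_m\rho_n^m\|Q^{[m]}\|$ and $T_nQ=\sum_mQ^{[m]}T_n(y_n^m)$. Thus $\|T_n\|\le\sup_m\rho_n^{-m}\|T_n(y_n^m)\|$.

For $m\ge1$, (B.2) and Lemma 4.1 bound this quantity by $\frac12e^{Ca_n+\|E_n\|}$. This suffices, since $Ca-\log2\le C'a^4$ for all $a>0$. For $m=0$ and $b_n\ne0$ we use $\|T_n1\|\le e^{Ca_n+\|E_n\|}$. For $m=0$ and $b_n=0$ we write $e^{-D_n}=e^{-D_n^0}+e^{-D_n^0}(e^{-E_n}-1)$. Lemma 4.1 then gives
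$$
\|T_n1\|\le1+Ca_n^4+C(e^{\|E_n\|}-1)\le\exp\big(C'(a_n^4+\|E_n\|)\big).
$$

**Step 2.** We bound the clipping errors in terms of
$$
\mathcal I_j:=\int|B-B^{(j)}|\,(B^2+\beta_j^2),\qquad\mathcal J_j:=2^{-\eta j}\beta_j\,\mathcal I_j\ \ge\ \mathcal I_j .
$$
Let $j=j(n)$ and $K=2^j$. By the addition formula,
$$
F_n(f):=P_n^{(1)}(f+y_n\psi_n)-P_{n-1}^{(1)}(f)=\lambda\sum_{k=1}^4\binom4kH_k(y_n;1)\int\psi_n^kH_{4-k}(f;c_{n-1}).
$$
With $U:=P_{n-1}^{(2)}+P_{n-1}^{(3)}$ we have $E_n=E_n'+E_n''$, where
$$
E_n':=F_n(B+Y_{n-1})-F_n(B^{(j)}+Y_{n-1}),\qquad E_n'':=U(B^{(j)}+Y_{n-1})-U(B^{(j(n-1))}+Y_{n-1}).
$$
In $E_n'$ the term $k=4$ cancels. By (B.1) and $c_{n-1}\lesssim\beta_j^2$,
$$
\sum_{j(n)=j}\|E_n'\|\lesssim\sum_{k=1}^3\int\sum_{j(n)=j}(\rho_n|\psi_n|)^k\,|B-B^{(j)}|\,(|B|+\beta_j)^{3-k}\lesssim\mathcal J_j .
$$
The term $E_n''$ vanishes unless $n=M_{j-1}+1$. In that case Lemma 3.2 gives
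$$
\|E_n''\|\lesssim(1+j)K^{21\eta+1/2}\|B^{(j)}-B^{(j-1)}\|_1\lesssim K\|B^{(j)}-B^{(j-1)}\|_1. \tag{B.7}
$$
This is $\lesssim1$ for $j=0$. For $j\ge1$ it is $\lesssim\mathcal I_j+\mathcal I_{j-1}$, because $K\le\beta_j^2\lesssim\beta_{j-1}^2$.

Finally, by (3.3),
$$
W_M-V_J(B+Y_M)=(\mu+48\lambda^2s_J)\int(B^{(J)}-B)(B^{(J)}+B+2Y_M).
$$
Since $|s_J|\lesssim\beta_J$, this has norm $\lesssim\mathcal I_J$. Altogether,
$$
\|W_M-V_J(B+Y_M)\|+\sum_{n=1}^M\|E_n\|\lesssim1+\sum_{j=0}^J\mathcal J_j. \tag{B.8}
$$

**Step 3.** We show that, with $K=2^j$,
$$
\mathcal J_j\lesssim\min\{K^{-\eta}\mathcal E,\ K^3\mathcal E^{3/4}\}. \tag{B.9}
$$
Since $\|B^{(j)}\|_4\lesssim\|B\|_4$, Hölder's inequality gives $\mathcal I_j\lesssim\beta_j^2\mathcal E^{3/4}$. As $\beta_j^3\le K^2$, this proves the second bound.

For the first bound, let $B^\sharp:=B-\max\{-\beta_j,\min\{B,\beta_j\}\}$, so that
$$
B-B^{(j)}=(1-S_j)B+S_jB^\sharp .
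$$
The operator $1-S_j$ annihilates every $\psi_i$ of level less than $j$. Also $\sum_i|b_i|\le|b|^2$, because the $b_i$ are integers. Thus (3.1) gives
$$
\|(1-S_j)B\|_2\lesssim K^{-1}\mathcal E^{1/2}\le\beta_j^{-1}\mathcal E^{1/2},\qquad\|(1-S_j)B\|_1\lesssim K^{-5/2}\mathcal E\le\beta_j^{-3}\mathcal E .
$$
From $|B^\sharp|\le|B|\mathbf 1_{|B|>\beta_j}$ we get
$$
\|S_jB^\sharp\|_2\lesssim\beta_j^{-1}\|B\|_4^2\le\beta_j^{-1}\mathcal E^{1/2},\qquad\|S_jB^\sharp\|_1\lesssim\beta_j^{-3}\|B\|_4^4\le\beta_j^{-3}\mathcal E .
$$
Therefore
$$
\mathcal I_j\le\|B-B^{(j)}\|_2\|B\|_4^2+\beta_j^2\|B-B^{(j)}\|_1\lesssim\beta_j^{-1}\mathcal E,
$$
which completes the proof of (B.9).

**Step 4.** We sum over the levels. The quantity $\sum_{j(n)=j}a_n\mathbf 1_{b_n\ne0}$ is at most $\min\{K^{-7/8}\mathcal E,8K^3\}$, so it obeys the bound (B.9) as well. We use the second bound in (B.9) for $K\le\mathcal E^{1/24}$ and the first one otherwise. With $\theta:=\eta/24$, (B.8) gives
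$$
\|W_M-V_J(B+Y_M)\|+\sum_{n=1}^M\big(\|E_n\|+a_n\mathbf 1_{b_n\ne0}\big)\lesssim\mathcal E^{7/8}+\mathcal E^{1-\theta}\lesssim\mathcal E^{1-\theta}. \tag{B.10}
$$
Together with (B.6), (4.3) and Lemma 4.1, this proves the claims about $T_n$ and $D_n$.

Each $h_l$ is a trigonometric polynomial, so $\langle h_l,\psi_i\rangle=0$ for all but finitely many $i$. Hence
$$
\|\langle h_l,B+Y_M\rangle\|\lesssim1+\|B\|_1\lesssim\mathcal E^{1/4}. \tag{B.11}
$$
The claim about $Q_M$ follows from (B.10) and (B.11). ∎

## C Proofs of Sec. 5

### C.1 Thm. 5.1

Since $Z_J(O)$ is bounded in $J$, the first claim follows once we show $|Z_{J+1}(O)-Z_J(O)|\lesssim2^{-J/40}$ for large $J$. We mark objects belonging to the cutoff $J+1$ by a hat, and we embed $\mathcal B_J$ in $\mathcal B_{J+1}$ by appending zeros. The objects $B$, $B^{(j)}$, $\mathcal E$, $\Xi$ and $\gamma_n$ do not depend on the cutoff. All norms are taken with $\rho=r$.

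**Step 1.** We discard the boxes of large energy. Let $R:=J/c_0$. By (4.4), the boxes with $\mathcal E(b)>R$ contribute $O(e^{-J})$ for either cutoff.

Let now $\mathcal E(b)\le R$. If $b_i\ne0$, then $K_i^{2\eta}\le R$, that is, $K_i\le R^{100}$. Consequently $\|B\|_\infty\lesssim R^{51}$. Set $j_*:=\lfloor J/20\rfloor$ and $n_*:=M_{j_*}$. For large $J$, uniformly in these $b$:

- $b$ is supported on levels less than $j_*$;
- $\|B\|_\infty\le\beta_{j_*}$;
- $\langle h_l,\psi_i\rangle=0$ for all $l$ and all $i>n_*$.

In particular, $B^{(j)}=B$ for all $j\ge j_*$. For both cutoffs, the recursion (4.1) therefore starts from $Q_*:=O(B+Y_{n_*})$.

**Step 2.** We remove the coordinates $n>n_*$. For these, $b_n=0$ and $D_n=D_n^0$, and $Q_*$ does not depend on $y_n$. By Lemma 4.1, $\|T_nQ_*-Q_*\|\lesssim a_n^4\|Q_*\|$. Using Prop. 4.2 and (4.3),
$$
|Q_0-T_1\cdots T_{n_*}Q_*|\le\sum_{n>n_*}|T_1\cdots T_{n-1}(T_nQ_*-Q_*)|\lesssim\Xi(b)^22^{-j_*/2}\lesssim\Xi(b)^22^{-J/40}.
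$$
The same holds with hats.

**Step 3.** We compare the operators for $n\le n_*$. Let $j=j(n)$ and $K=2^j$, and use the notation of Appendix B. Lemma 3.2 (ii) gives $\|\hat u_k-u_k\|\lesssim\omega_j$. By (B.5), it follows that $\|\hat D_n^0-D_n^0\|\lesssim\omega_j$. The term $E_n'$ does not depend on the cutoff. The term $E_n''$ is nonzero for at most one $n$ per level, and as in (B.7),
$$
\|\hat E_n''-E_n''\|\lesssim\omega_jK\beta_j\le\omega_jK^2 .
$$
Summing, we find
$$
\sum_{n\le n_*}\|\hat D_n-D_n\|\lesssim\sum_{j\le j_*}8^j\omega_j\lesssim2^{16j_*/5-J/5}\le2^{-J/25}.
$$
By (B.2) and Prop. 4.2, $\|\hat T_n-T_n\|\le\Xi(b)\|\hat D_n-D_n\|$. We replace the operators one at a time and combine the result with Step 2. This yields
$$
|\hat Q_0(b)-Q_0(b)|\lesssim\Xi(b)^42^{-J/40}.
$$
Moreover,
$$
\frac{w_{J+1}(b)}{w_J(b)}=\prod_{j(i)=J+1}\mathbb P(|g_i|<\tau_i)=1+O(2^{-J}).
$$
Summing over $b$, with (4.4) applied to the whole of $\mathcal B_J$, proves the rate.

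**Step 4.** We prove positivity. Let $\lambda>0$, $\mu\in\mathbb R$ and $O=1$. All terms in (4.2) are positive, and we keep only $b=0$. For this box, $Q_M=1$ and $D_n=D_n^0$ is real. By Lemma 4.1, at every point of the box,
$$
T_n1\ge\max\{1-Ca_n^4,\ e^{-Ca_n}\}\ge e^{-C'a_n^4}.
$$
The $T_n$ preserve pointwise inequalities. Hence $Z_J(1)\ge\pi_J(0)\exp(-C'\sum_na_n^4)$. By Lemma 3.3 and (4.3), this is bounded below by a positive constant. ∎

## D Proofs of Sec. 6

### D.1 Thm. 6.1

We have $r_i\ge2$ and $\sum_ir_i^{-800}\le\sum_iK_i^{-4}<\infty$. Therefore
$$
|\Lambda_L|\le\sum_\nu(L/r^\nu)^{800}=L^{800}\prod_{i\le M}(1-r_i^{-800})^{-1}\lesssim L^{800}.
$$
By the definition of $\Lambda_L$, and by Prop. 4.2 with $\rho=r^2$,
$$
\|(1-\Pi_L)Q_n\|_r\le L^{-1}\|Q_n\|_{r^2}\le L^{-1}\Xi(b)^2 .
$$
The projection $\Pi_L$ is a contraction, and
$$
Q_{n-1}-\tilde Q_{n-1}=(1-\Pi_L)Q_{n-1}+\Pi_LT_n(Q_n-\tilde Q_n).
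$$
Iterating this identity produces at most $M+1$ terms. By Prop. 4.2 with $\rho=r$, each has norm at most $L^{-1}\Xi(b)^3$. ∎

### D.2 Thm. 2.2

By (6.2), it remains to evaluate $\sum_{b\in\mathcal S}w_J(b)\tilde Q_0(b)$ to accuracy $O(\varepsilon)$. Below, "polynomial" means at most $C\varepsilon^{-p'}$. We call a number *accessible* if it can be computed to any accuracy $\delta\in(0,1)$ with $C(\varepsilon\delta)^{-p'}$ bit operations. In both cases $p'$ is independent of $\lambda,\mu,O$. The quantities $2^J$, $M$, $R$, $L$ and $|\Lambda_L|$ are polynomial.

**Step 1.** We list the boxes and the monomials. By Lemma 3.3 with $s=c_0$, the number of $b$ with $|b|^2\le R$ is $\lesssim e^{c_0R}\lesssim\varepsilon^{-1}$. This set and $\Lambda_L$ are defined by integer inequalities, and both are closed under setting coordinates to zero. A depth-first search lists them in polynomial time.

The Fourier coefficients of the $\psi_i$ and of $B$ are accessible, hence so is $\mathcal E(b)$. This yields $\mathcal S$. For $b\in\mathcal S$ we have
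$$
\Xi(b)\le\exp(C(R+1)^{1-\theta})\lesssim\varepsilon^{-1}.
$$

**Step 2.** We compute the scalar data for $b\in\mathcal S$. The Fourier coefficients of $B^{(j)}$ are integrals over $\mathbb T$ of functions with polynomial Lipschitz constants. They are accessible by Riemann sums.

By the cumulant formulas in Appendix A.2, each coefficient of $W_n$ is a sum of polynomially many products. Each product has a bounded number of factors, which are accessible and polynomially bounded. Since $W_n$ has degree at most $8$ in at most $M$ variables, $D_n$ is accessible in the norm $\|\cdot\|_r$. So are $W_M-V_J(B+Y_M)$ and the $\langle h_l,B+Y_M\rangle$.

The weight $w_J(b)$ is a product of $M+1$ accessible numbers of modulus at most one. Finally, the logarithm of the density of $\gamma_n$ has Lipschitz constant at most $|b_n|+\tau_n$. After division by its maximum, the density therefore has integral at least $1/(e(|b_n|+\tau_n))$. Riemann sums then give the normalized moment $r_n^{-m}\int y^m\,\mathrm d\gamma_n$ to accuracy $\delta$ in time polynomial in $m$, $1/\varepsilon$ and $1/\delta$.

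**Step 3.** We compute the matrix of $\Pi_LT_n$ in the basis $y^\nu/r^\nu$, $\nu\in\Lambda_L$. In this basis, $\|\cdot\|_r$ is the $\ell^1$ norm. Let $D$ be a polynomial of degree at most $8$ with dyadic coefficients and $\|D-D_n\|_r\le\delta\le1$. Let $k:=\lceil\log_2(1/\delta)\rceil$. By Prop. 4.2,
$$
\Big\|e^{-D_n}-\sum_{m\le k}\frac{(-D)^m}{m!}\Big\|_r\le\delta e^{\|D_n\|_r+1}+2^{-k}e^{2\|D\|_r}\lesssim\delta\,\Xi(b)^2 .
$$

Since $\Lambda_L$ is downward closed, a monomial whose exponent in $y_1,\dots,y_{n-1}$ lies outside $\Lambda_L$ cannot contribute to $\Pi_LT_n$, and neither can its multiples. We may thus discard such monomials after every multiplication, while keeping all powers of $y_n$. The Taylor sum is then found by exact rational arithmetic on at most $(8k+1)|\Lambda_L|$ coefficients.

We multiply the Taylor sum by a basis monomial and integrate in $y_n$, using normalized moments of order at most $8k+\log_2L$ computed to accuracy $\delta$. This gives each column of the matrix with $\ell^1$ error $\lesssim\delta\,\Xi(b)^2$. Hence $\Pi_LT_n$ is accessible in operator norm. By (B.10) and (B.11), the same procedure shows that $\Pi_LQ_M$ is accessible.

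**Step 4.** We run the recursion. Compute dyadic approximations of $\Pi_LQ_M$ and of the $M$ matrices, each with error at most $\delta:=\varepsilon/(M+1)$, and multiply them exactly. The number of digits grows at most linearly with the number of factors, so this takes polynomial time. By Prop. 4.2, the result differs from $\tilde Q_0(b)$ by at most
$$
\Xi(b)^2\big((1+\delta)^{M+1}-1\big)\lesssim\varepsilon\,\Xi(b)^2 .
$$
By (4.4), these errors contribute $O(\varepsilon)$ to the sum over $b$. Since $|\mathcal S|\lesssim\varepsilon^{-1}$ and $|\tilde Q_0(b)|\le\Xi(b)^2\lesssim\varepsilon^{-2}$, it suffices to compute the weights to accuracy $\varepsilon^4$.

The total error is $O(\varepsilon)$ and the total cost is polynomial. Replacing $\varepsilon$ by a small constant multiple of it gives the claim for $Z(O)$. For real parameters, $Z(1)$ is a positive constant by Thm. 5.1, so the claim for $Z(O)/Z(1)$ follows. ∎
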